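\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbf G}
\newcommand{\Ed}{\mathsf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Sharp fluctuation bounds for random surfaces]{Sharp fluctuation bounds for random surfaces via stability in the Pr\'ekopa--Leindler inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random surface; hammock potential; localization; stability; Pr\'ekopa--Leindler inequality.}

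\begin{document}

\begin{abstract}
We prove that the covariance of a random surface with an arbitrary even convex potential is comparable, from above and from below, to that of the Gaussian free field. This holds on every finite graph, and once the scale of the potential is fixed, the constants depend only on the maximal degree. For convex potentials this settles a problem of Brascamp, Lieb and Lebowitz (1975). In particular, a uniformly random real Lipschitz function on a box of size $n$ in $\Z^d$ has central variance of order $\log n$ when $d=2$. For every $d\ge3$ it is localized, and its maximum has order $(\log n)^{1/d}$. The upper bounds are transferred from an infinitesimal stability estimate for the Pr\'ekopa--Leindler inequality.
\end{abstract}
\maketitle

\section{Introduction}

A basic question in the theory of random surfaces is whether the size of their fluctuations depends on the interaction or only on the underlying graph. Consider a finite connected simple graph, with degrees at most $D$, whose vertices are split into two non-empty sets: the free vertices $\Omega$ and the boundary $\partial$. Functions $\phi\in\R^\Omega$ are extended by zero to $\partial$. Let $\Ed$ be the set of edges meeting $\Omega$, oriented arbitrarily, and put $\nabla_e\phi=\phi(y)-\phi(x)$ for $e=(x,y)$. The \emph{random surface} with potential $U$ is the probability measure
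\begin{equation}\label{model}
\mu(\mathrm d\phi)=Z^{-1}e^{-H(\phi)}\dd\phi,\qquad H(\phi)=\sum_{e\in\Ed}U(\nabla_e\phi).
\end{equation}
For $U(s)=s^2/2$ this is the Gaussian free field. Its covariance is the Green operator $\G$, defined by
$$\la\G^{-1}v,v\ra=\|\nabla v\|^2:=\sum_{e\in\Ed}(\nabla_ev)^2 .$$

Brascamp, Lieb and Lebowitz \cite{BLL} conjectured that very general potentials produce fluctuations of the same order. In a box of size $n$ in $\Z^d$, the variance should grow like $\log n$ for $d=2$ and stay bounded for $d\ge3$; see also the survey of Velenik \cite{Ve}. They singled out the \emph{hammock potential}, equal to $0$ on $[-1,1]$ and to $+\infty$ elsewhere, for which $\mu$ is the uniform measure on $1$-Lipschitz functions.

When $U''\ge\kappa>0$, the upper bound follows from the variance inequality of Brascamp and Lieb \cite{BL}, the infinitesimal form of the Pr\'ekopa--Leindler inequality. Magazinov and Peled \cite{MaP} obtained it on tori for convex potentials with $U''>0$ almost everywhere, using quantitative log-concavity and reflection positivity. Sellke \cite{Se} proved localization for $d\ge3$, without convexity, for even potentials with $U'(s)\ge\min\{\varepsilon s,(1+\varepsilon)/s\}$ on $(0,\infty)$. These results exclude potentials that are flat near the origin. For the hammock potential, Peled \cite{Pe} proved localization in sufficiently high dimensions. As far as we know, localization on $\Z^3$ and the logarithmic upper bound on $\Z^2$ have remained open.

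Planar lower bounds were proved in \cite{BLL}, by Ioffe, Shlosman and Velenik \cite{ISV}, and by Mi\l o\'s and Peled \cite{MiP}. The last work covers the hammock potential on tori.

Our goal is to solve the problem for all even convex potentials. Our use of stability has a precedent in work of Balogh and Krist\'aly \cite{BK}. They apply a stability result for the Pr\'ekopa--Leindler inequality to a one-parameter family of triples built from the problem at hand, and let the parameter tend to zero. In this way they pass through the Hopf--Lax semigroup to logarithmic Sobolev inequalities. Our scheme is
\begin{center}
\fbox{\parbox{3.3cm}{Stability in\\ Pr\'ekopa--Leindler}} $\Longrightarrow$
\fbox{\parbox{3.9cm}{Covariance inequality\\ not involving $U''$}} $\Longrightarrow$
\fbox{\parbox{3.5cm}{Gaussian bounds for\\ random surfaces}}
\end{center}
As in \cite{BK}, the stability constant has to survive a limit, which is now also the limit $|\Omega|\to\infty$. The constants in the general results of Figalli, van Hintum and Tiba \cite{FHT} and of Machado and Ramos \cite{MR} depend on the dimension. We use instead Theorem \ref{thm-PL} below, whose remainder is a sum of local terms.

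Call $U:\R\to(-\infty,+\infty]$ \emph{admissible} if it is even and convex and $0<\int e^{-U}<\infty$. Its \emph{scale} is
$$r=\sup\{s:U(s)\le U(0)+1\}\in(0,\infty).$$

\begin{theorem}\label{thm-main}
For every $D$ there are constants $c(D),C(D)>0$ such that, for every graph as above, every admissible potential and every $f\in\R^\Omega$,
\begin{equation}\label{main}
c(D)\,r^2\la\G f,f\ra\le\Var_\mu\la f,\phi\ra\le C(D)\,r^2\la\G f,f\ra .
\end{equation}
\end{theorem}

Thus, along an exhaustion of an infinite connected graph of bounded degree, the variance at a vertex stays bounded if and only if the graph is transient. The dependence on $D$ cannot be removed. On the complete graph with $n$ vertices, one of them pinned, the hammock surface has variance of order $1$, whereas $\G(x,x)=2/n$.

The same scheme gives an estimate of Hopf--Lax type, and hence tail bounds.

\begin{theorem}\label{thm-tail}
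For every $D$ there is $c(D)>0$ such that the following holds in the setting of Theorem \ref{thm-main}. Put
$$\Phi(s)=\frac{s^2}{1+|s|},\qquad \cI(v)=c(D)\sum_{e\in\Ed}\Phi\Big(\frac{\nabla_ev}{r}\Big),\qquad \mathbf Qg(\phi)=\inf_{\psi\in\R^\Omega}\{g(\psi)+\cI(\phi-\psi)\}.$$
Then $\int e^{\mathbf Qg}\dd\mu\le1$ for every linear function $g$, and every closed convex set $A\subset\R^\Omega$ satisfies
\begin{equation}\label{tail}
\mu(A)\le\exp\big(-\inf_A\cI\big).
\end{equation}
\end{theorem}

For random Lipschitz functions these results take the following form.

\begin{theorem}\label{thm-Lip}
Let $n\ge2$, let $\Omega=\{-n,\dots,n\}^d\subset\Z^d$ with outer boundary $\partial$, and let $U$ be the hammock potential. With constants depending only on $d$:
\begin{itemize}
\item[(i)] if $d=2$, then $\Var\phi(0)\asymp\log n$ and $\E\max|\phi|\le C\log n$;
\item[(ii)] if $d\ge3$, then $\Var\phi(x)\asymp1$ and $\mu(|\phi(x)|\ge t)\le2e^{-ct^d}$ for all $x\in\Omega$ and $t\ge1$, and
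$$\E\max|\phi|\asymp(\log n)^{1/d}.$$
\end{itemize}
\end{theorem}

Section \ref{sec-PL} contains the stability estimate, and Section \ref{sec-cov} turns it into a covariance inequality. Theorems \ref{thm-main} and \ref{thm-tail} are proved in Section \ref{sec-proof}, where the lower bound in \eqref{main} is obtained by a separate argument. Section \ref{sec-Lip} treats Lipschitz functions, and Section \ref{sec-final} collects further remarks. The Appendix supplies the moment map used in Section \ref{sec-PL}.

\section{Preliminaries: infinitesimal stability in the Pr\'ekopa--Leindler inequality}\label{sec-PL}

Let $L_0,L_1,\dots,L_k$ be affine functions on $\R^N$, with $\theta_j=\nabla L_j\neq0$ for $j\ge1$. Assume that
$$V=L_0+\sum_{j=1}^ke^{L_j}$$
satisfies $\int e^{-V}=1$. Write $\E$ for the expectation under $e^{-V}$ and $\Sigma$ for its covariance matrix. The convex function $V$ grows at least linearly, so $e^{L_j}\le C(1+|V|)$. Hence all polynomials in $x$ and the $e^{L_j}$ are integrable. Set
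$$p_j=\E e^{L_j}>0,\qquad n_j=\Cov(L_j,e^{L_j})>0 .$$

Given $a\in\R^k$, let $u_s=\exp(-L_0-\sum_je^{L_j+sa_j})$. By convexity, $u_0(\frac{x+y}2)\ge\sqrt{u_s(x)u_{-s}(y)}$. The Pr\'ekopa--Leindler inequality therefore gives, for small $s$,
$$\int u_0=(1+\varepsilon(s))\Big(\int u_s\Big)^{1/2}\Big(\int u_{-s}\Big)^{1/2},\qquad\varepsilon(s)\ge0 .$$
Let $b(s)$ be the barycenter of $u_s$.

\begin{theorem}\label{thm-PL}
With this notation,
\begin{equation}\label{PL}
\lim_{s\to0}\frac{2\varepsilon(s)}{s^2}+\la\Sigma^{-1}b'(0),b'(0)\ra\ \ge\ \sum_{j=1}^k\frac{p_j^2}{p_j+n_j}\,a_j^2 .
\end{equation}
\end{theorem}

The proof uses the moment maps of Cordero-Erausquin and Klartag \cite{CK}, together with identities of Klartag \cite{Kl} and Fathi \cite{Fa}. The idea of Steps 3 and 4, a Bochner computation in moment coordinates whose remainder is a square, is not ours. To the best of our knowledge it originates in the proof of the logarithmic Brunn--Minkowski inequality \cite{OAI}; a centered version of that inequality is the subject of Liu, Sun and Xiong \cite{LSX}. We claim no priority for Theorem \ref{thm-PL}. We prove it in full because we need this particular form, without symmetry assumptions.

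\begin{proof}
\textbf{Step 1:} \emph{reduction to a variance inequality.} Let $g=\sum_ja_je^{L_j}$. Differentiation under the integral shows that the limit in \eqref{PL} equals $\sum_jp_ja_j^2-\Var g$, and that $b'(0)=-\Cov(x,g)$. Thus \eqref{PL} is equivalent to
\begin{equation}\label{var}
\min_{\ell\ \mathrm{affine}}\E(g-\ell)^2\le\sum_j\frac{p_jn_j}{p_j+n_j}\,a_j^2 .
\end{equation}
By dominated convergence, it suffices to prove \eqref{var} after adding $\kappa|x|^2/2$ to $V$, with $\kappa>0$, and renormalizing. We may also translate the measure so that it is centered. From now on,
\begin{equation}\label{hess}
V''=\kappa I+\sum_je^{L_j}\theta_j\otimes\theta_j .
\end{equation}
We shall show that every $f\in L^2(e^{-V})$ orthogonal to the affine functions satisfies
\begin{equation}\label{dual}
\E f^2\ge\sum_j\Big(\frac1{p_j}+\frac1{n_j}\Big)\big(\E fe^{L_j}\big)^2 .
\end{equation}
For $f=g-\ell$ with the optimal $\ell$ we have $\E f^2=\sum_ja_j\E fe^{L_j}$, so \eqref{dual} and the Cauchy--Schwarz inequality give \eqref{var}.

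\textbf{Step 2:} \emph{moment coordinates.} Let $\varphi$ be given by Proposition \ref{prop-moment}, and write $x=\nabla\varphi(z)$. We regard
$$\tau_{ij}=\varphi_{ij}(z),\qquad C_{ijl}=\varphi_{ijl}(z)$$
as functions of $x$, and denote the inverse of $\tau$ by $(\tau^{ij})$. Recall that $0\prec\tau\preceq\kappa^{-1}I$. In Steps 2 and 3 repeated indices are summed. We put $\partial_i=\partial/\partial x_i$, $V_i=\partial_iV$ and $\delta_i=\partial_i-V_i$. Note that $\partial/\partial z_i=\tau_{ia}\partial_a$.

The transport equation reads $\log\det\tau=V(x)-\varphi(z)$. Differentiating it in $z_i$ gives
\begin{equation}\label{stein}
\delta_a\tau_{ai}=\tau^{ab}C_{abi}-\tau_{ia}V_a=-x_i .
\end{equation}
Hence the symmetric operator $\cL w=\delta_a(\tau_{ab}\partial_bw)$ equals $\tau_{ab}\partial_a\partial_bw-x_a\partial_aw$. We have $\cL\tau_{ij}=\tau^{ab}\varphi_{abij}-V_aC_{aij}$, so differentiating \eqref{stein} in $z_j$ gives
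\begin{equation}\label{Ltau}
\cL\tau_{ij}=-\tau_{ij}+(\tau V''\tau)_{ij}+\tau^{ac}\tau^{bd}C_{abi}C_{cdj}.
\end{equation}
For smooth compactly supported vector fields $X,Y$, two integrations by parts yield
\begin{equation}\label{bochner}
\E[(\delta_jX_j)(\delta_lY_l)]=\E[\la V''X,Y\ra+\partial_lX_j\,\partial_jY_l].
\end{equation}

\textbf{Step 3:} \emph{the Bochner computation.} For $w\in C_c^\infty(\R^N)$, let
$$Q=(\partial_i\partial_jw),\quad R=Q\tau,\quad B=\tau Q\tau,\quad M=Q\tau Q,\quad W_i=\delta_jB_{ij},\quad f=\delta_iW_i .$$
We have
$$W_i=\tau_{ia}\cL\partial_aw+C_{iab}Q_{ab}=\tau_{ia}\partial_a(\cL w+w),$$
and so $f=(\cL^2+\cL)w$. We claim that
\begin{equation}\label{key}
\E f^2\ge\E\la V''W,W\ra+\mathcal V,\qquad\text{where }\ \mathcal V=\E\tr(V''B\tau^{-1}B).
\end{equation}

Let $W'=(\partial_lW_i)_{i,l}$. By \eqref{bochner}, the claim amounts to $\E\tr(W'^2)\ge\mathcal V$. Since $W$ is a gradient in the variable $z$, we have $W'=P\tau^{-1}$ with $P$ symmetric. Therefore $W'+\tau Q=(P+B)\tau^{-1}$ has real eigenvalues, and
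\begin{equation}\label{sq}
\tr(W'^2)\ge-2\tr(W'\tau Q)-\tr(\tau Q\tau Q).
\end{equation}
Integrating by parts and applying \eqref{bochner} to the rows of $B$ and $R$, we find
$$-\E\tr(W'\tau Q)=-\E[\partial_lW_i\,R_{il}]=\E[(\delta_jB_{ij})(\delta_lR_{il})]=\mathcal V+\E[\partial_lB_{ij}\,\partial_jR_{il}].$$
Multiplying \eqref{Ltau} by $M_{ij}$ and integrating, we find
$$\E\tr(\tau Q\tau Q)=\mathcal V+\E[\partial_lM_{ij}\,C_{ijl}+M_{ij}\tau^{ac}\tau^{bd}C_{abi}C_{cdj}].$$
Thus \eqref{sq} gives $\E\tr(W'^2)\ge\mathcal V+\E\,\Xi$, with
$$\Xi=2\,\partial_lB_{ij}\,\partial_jR_{il}-\partial_lM_{ij}\,C_{ijl}-M_{ij}\tau^{ac}\tau^{bd}C_{abi}C_{cdj}.$$

The scalar $\Xi$ is unchanged by a linear change of $x$ accompanied by the dual change of $z$. We may therefore compute it at a point where $\tau=I$, so that $\partial_l\tau_{ij}=C_{ijl}$. Put
$$S_{ijl}=\partial_i\partial_j\partial_lw,\qquad J_{ijl}=Q_{ia}C_{ajl},\qquad \tilde J_{ijl}=J_{jil}.$$
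Then $\la S,\tilde J\ra=\la S,J\ra$, and
\begin{gather*}
\partial_lB_{ij}=(S+J+\tilde J)_{ijl},\qquad \partial_jR_{il}=(S+J)_{ijl},\\
\partial_lM_{ij}\,C_{ijl}=2\la S,J\ra+\la J,\tilde J\ra,\qquad M_{ij}C_{abi}C_{abj}=|J|^2 .
\end{gather*}
It follows that
$$\Xi=2|S|^2+4\la S,J\ra+|J|^2+\la J,\tilde J\ra=\tfrac12|2S+J+\tilde J|^2\ge0,$$
which proves \eqref{key}.

\textbf{Step 4:} \emph{proof of \eqref{dual}.} For $f$ as in Step 3 and each fixed $j$,
$$\E fe^{L_j}=-\E[e^{L_j}\la\theta_j,W\ra]=\E[e^{L_j}\la B\theta_j,\theta_j\ra].$$
Since $\tau$ is bounded and $e^{-V}$ has Gaussian tails, \eqref{stein} also gives
$$\E[e^{L_j}\la\tau\theta_j,\theta_j\ra]=\E[e^{L_j}\la\theta_j,x\ra]=n_j .$$
Using $\la B\theta,\theta\ra^2\le\la\tau\theta,\theta\ra\la B\tau^{-1}B\theta,\theta\ra$ and the Cauchy--Schwarz inequality, we obtain
$$\frac{(\E fe^{L_j})^2}{p_j}\le\E[e^{L_j}\la\theta_j,W\ra^2],\qquad\frac{(\E fe^{L_j})^2}{n_j}\le\E[e^{L_j}\la B\tau^{-1}B\theta_j,\theta_j\ra].$$
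Summing over $j$ and using \eqref{hess} and \eqref{key} proves \eqref{dual} for these $f$.

It remains to see that they are dense in the orthogonal complement of the affine functions. The operator $\cL$ is the Laplacian associated with the measure $e^{-V}\mathrm dx$ and the Riemannian metric $\tau^{-1}\succeq\kappa I$, which is complete. By Chernoff's theorem \cite{Ch}, all powers of such a Laplacian are essentially self-adjoint on $C_c^\infty$. (The theorem is applied to $\mathrm d+\mathrm d^*$, with the weight included in the bundle metric.) Hence $C_c^\infty$ is a core for the self-adjoint operator $T=\cL^2+\cL$, and $T(C_c^\infty)$ is dense in $(\ker T)^\perp$.

If $w\in\ker T$, choose $w_m\in C_c^\infty$ with $w_m\to w$ and $Tw_m\to0$ in $L^2$. Two integrations by parts give
$$\E\tr(w_m''\tau w_m''\tau)=\E[w_mTw_m]\to0 .$$
So $w''=0$ in the sense of distributions. Thus $\ker T$ consists of affine functions, and \eqref{dual} follows.
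\end{proof}

\section{From PL to a covariance inequality}\label{sec-cov}

An admissible potential will be called \emph{regular} if $U(0)=0$, $U(1)=1$ and
$$U(s)=\frac1q\log\sum_{j}e^{q(\alpha_js+\beta_j)}$$
for some $q\ge1$ and finitely many real $\alpha_j,\beta_j$. Such a potential is smooth, with $U'$ and $U''$ bounded. By convexity, $U(s)\ge|s|-1$ on $\R$, $U(s)\le|s|$ on $[-1,1]$, and $|U'|\le2$ on $[-\frac12,\frac12]$.

In this section $U$ is regular. Let $\Psi(f)=\log\int e^{\la f,\phi\ra}\dd\mu$, fix $f$ with $\Psi(f)<\infty$, and let $\E$ and $\Sigma_f$ denote the expectation and covariance matrix of $\mu_f=e^{\la f,\phi\ra-\Psi(f)}\mu$. We write
$$\eta_e=\nabla_e\phi,\qquad m_e=\E\eta_e,\qquad\omega_e=\min_{t\in\R}\E|U'(\eta_e)-t| .$$

\begin{lemma}\label{lem-mom}
For every edge, $\E[(\eta_e-m_e)U'(\eta_e)]\le1$. If $|m_e|\le\frac18$, then $\E|\eta_e-m_e|\le3$ and $\E|U'(\eta_e)|\le5$.
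\end{lemma}

\begin{proof}
We drop the index $e$. By Pr\'ekopa's theorem, $\eta$ has density $e^{-U-\tilde U}$ with $\tilde U$ finite and convex. Integration by parts gives $\E[(\eta-m)(U'+\tilde U')(\eta)]=1$. The contribution of $\tilde U'$ is non-negative by monotonicity, which proves the first claim. For $|m|\le\frac18$, the other two follow by integrating
\begin{gather*}
|\eta|\le1+U(\eta)\le1+U(m)+(\eta-m)U'(\eta),\\
|U'(\eta)|\le2+\tfrac83(\eta-m)(U'(\eta)-U'(m)).\qedhere
\end{gather*}
\end{proof}

The next result is the first implication of our scheme. We apply Theorem \ref{thm-PL} to translates of one function. Their deficit vanishes, so the barycenter term has to dominate the whole remainder.

\begin{proposition}\label{prop-cov}
For every $v\in\R^\Omega$,
$$\la\Sigma_f^{-1}v,v\ra\ge\frac13\sum_{e\in\Ed}\omega_e^2\,(\nabla_ev)^2 .$$
\end{proposition}

\begin{proof}
On $\R^\Omega\times\R^\Ed$, with variables $(\phi,y)$, take
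$$L_0=-\la f,\phi\ra+\sum_ey_e+\mathrm{const},\qquad L_{e,j}=q(\alpha_j\eta_e+\beta_j-y_e).$$
Let $\Gamma_e=\sum_je^{L_{e,j}}=e^{q(U(\eta_e)-y_e)}$. The change of variables $y_e\mapsto\Gamma_e$ shows that, under $e^{-V}$, the vector $\phi$ has law $\mu_f$ and the $\Gamma_e$ are Gamma variables of shape $1/q$, independent of $\phi$. In particular, $\E\Gamma_e=1/q$ and $\Cov(\log\Gamma_e,\Gamma_e)=1$.

We can write $e^{L_{e,j}}=\Gamma_e\pi_j(\eta_e)$, where $\pi_j>0$, $\sum_j\pi_j=1$ and $\sum_j\alpha_j\pi_j=U'$. Since $-qy_e=\log\Gamma_e-qU(\eta_e)$, Lemma \ref{lem-mom} gives
\begin{equation}\label{three}
\sum_j(p_{e,j}+n_{e,j})=\frac1q+\E[(\eta_e-m_e)U'(\eta_e)]+1\le3 .
\end{equation}

Given $t\in\R^\Ed$, choose $a_{e,j}=q(\alpha_j\nabla_ev-t_e)$. Then $u_s$ is a constant multiple of $u_0(\cdot+s(v,t))$, with constant $e^{s\la\nabla L_0,(v,t)\ra}$. So $\varepsilon(s)=0$ and $b'(0)=-(v,t)$. Moreover,
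$$\sum_jp_{e,j}|a_{e,j}|=\E\sum_j\pi_j(\eta_e)|\alpha_j\nabla_ev-t_e|\ge\E|U'(\eta_e)\nabla_ev-t_e|\ge\omega_e|\nabla_ev| .$$
By \eqref{PL}, \eqref{three} and the Cauchy--Schwarz inequality in $j$,
$$\la\Sigma^{-1}(v,t),(v,t)\ra\ge\frac13\sum_e\omega_e^2(\nabla_ev)^2 .$$
By the Schur complement formula, the minimum of the left side over $t$ is $\la\Sigma_f^{-1}v,v\ra$.
\end{proof}

Bounding $\omega_e$ from below is a local problem. Let $\mathsf N(e)$ be the set of edges in $\Ed$ having an endpoint at distance at most $1$ from an endpoint of $e$. This relation is symmetric, and $|\mathsf N(e)|\le K:=2D^2$.

\begin{lemma}\label{lem-omega}
If $|m_{e'}|\le\frac18$ for all $e'\in\mathsf N(e)$, then $\omega_e\ge c(D)>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{the surface is nearly flat near $e$ with positive probability.} Let
$$A=\{|\eta_{e'}|\le\tfrac14\ \text{ for all }e'\in\mathsf N(e)\}.$$
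The vector $Y=(\eta_{e'}-m_{e'})_{e'\in\mathsf N(e)}$ is centered and has a log-concave density $\varrho$ on a subspace of dimension $k\le K$. For such densities $\sup\varrho\le e^k\varrho(0)$, by Fradelizi \cite{Fr}. Hence $\varrho(\lambda y)\ge e^{-K}\varrho(y)$ for $\lambda\in(0,1)$. By Lemma \ref{lem-mom} and Markov's inequality, $\|Y\|_\infty\le6K$ with probability at least $\frac12$. Taking $\lambda=1/(48K)$, we get
$$\mu_f(A)\ge\mu_f(\|Y\|_\infty\le\tfrac18)\ge\tfrac12(48eK)^{-K}.$$

\textbf{Step 2:} \emph{stretching the edge.} Since $U'$ is odd, we may orient $e=(x,y)$ so that $y\in\Omega$. Define $\zeta\in\R^\Omega$ as follows. If $x\in\Omega$, put $\zeta(y)=\frac12$ and $\zeta(x)=-\frac12$. If $x\in\partial$, put $\zeta(y)=1$ and $\zeta=\frac12$ at the free neighbors of $y$. Put $\zeta=0$ elsewhere.

Then $\nabla_e\zeta=1$, and $\nabla\zeta$ vanishes outside $\mathsf N(e)$. Every edge $e'$ satisfies either $|\nabla_{e'}\zeta|\le\frac12$ or $\eta_{e'}\equiv\pm\eta_e$. Integration by parts and Lemma \ref{lem-mom} give
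$$|\la f,\zeta\ra|=\Big|\sum_{e'}\nabla_{e'}\zeta\;\E U'(\eta_{e'})\Big|\le5K .$$

Take a line in direction $\zeta$ that meets $A$, and parametrize it by $s=\eta_e$. For $|s|\le1$, all edges in $\mathsf N(e)$ satisfy $|\eta_{e'}|\le1$, so that $0\le U(\eta_{e'})\le1$. The logarithm of the density of $\mu_f$ therefore oscillates by at most $11K$ on this segment. The part of the line in $A$ lies in $\{|s|\le\frac14\}$, and $\int_0^1U'=1$. Integrating over all such lines, we see that the positive and negative parts of $U'(\eta_e)$ both have expectation at least $e^{-11K}\mu_f(A)$. Since $\omega_e$ is at least the smaller of these two expectations, the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{thm-main} and \ref{thm-tail}}\label{sec-proof}

\subsection{Reduction to regular potentials}
After rescaling and subtracting a constant, $r=1$ and $U(0)=0$. Away from the endpoints of its domain, $U$ is an increasing limit of even functions that are maxima of finitely many affine functions. Each maximum $\max_j\ell_j$ is the uniform limit of $\frac1q\log\sum_je^{q\ell_j}$ as $q\to\infty$. The scales of the resulting approximations tend to $1$, because $U<1$ on $(-1,1)$ and $U>1$ outside $[-1,1]$. Normalizing them, we obtain regular potentials $U_k\to U$ almost everywhere.

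Since $U_k(s)\ge|s|-1$, dominated convergence shows that the densities \eqref{model} converge almost everywhere and that their covariances converge. Hence \eqref{main} passes to the limit. By Fatou's lemma, so does the inequality
\begin{equation}\label{laplace}
\Psi\le\cI^*,
\end{equation}
where $*$ denotes the Legendre transform.

Theorem \ref{thm-tail} follows from \eqref{laplace}. Indeed, $\mathbf Qg=g-\cI^*(f)$ for $g=\la f,\cdot\ra$, which gives its first assertion. Next, $\cI$ is convex, coercive and $C^1$. If $v$ minimizes $\cI$ on $A$ and $f$ is the gradient of $\cI$ at $v$, then $\la f,\cdot\ra\ge\la f,v\ra$ on $A$. Markov's inequality gives $\mu(A)\le e^{\cI^*(f)-\la f,v\ra}=e^{-\cI(v)}$.

It thus suffices to prove \eqref{main} and \eqref{laplace} for regular $U$. Below, $c$ and $C$ are positive constants depending only on $D$.

\subsection{The upper bounds}

\textbf{Step 1:} \emph{the upper bound in \eqref{main}.} For $f=0$, all $m_e$ vanish by symmetry. Proposition \ref{prop-cov} and Lemma \ref{lem-omega} give $\Sigma_0^{-1}\succeq c\,\G^{-1}$, that is, $\Sigma_0\preceq C\G$.

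\textbf{Step 2:} \emph{proof of \eqref{laplace}.} The domain of $\Psi$ is open, because integrable log-concave functions decay exponentially, and $\mu$ has full support. By the standard theory of exponential families, the gradient of $\Psi$ is a diffeomorphism of this domain onto $\R^\Omega$. The Hessian of $\Psi^*$ at $v$ is $\Sigma_f^{-1}$, where $\mu_f$ has mean $v$. Also, $\Psi^*$ and its gradient vanish at $0$.

Fix $v$, and put $a_e=|\nabla_ev|$ and $M_e=\max_{e'\in\mathsf N(e)}a_{e'}$. For $0\le t\le1/(8(1+M_e))$, Lemma \ref{lem-omega} applies to the edge $e$ and to the tilted measure with mean $tv$. By Taylor's formula and Proposition \ref{prop-cov},
$$\Psi^*(v)=\int_0^1(1-t)\la(\Psi^*)''(tv)v,v\ra\dd t\ge c\sum_e\frac{a_e^2}{1+M_e}.$$
Let $\Ed'=\{e:M_e>2Ka_e\}$. By the convexity of $\Phi$,
$$\sum_{e\in\Ed'}\Phi(a_e)\le\frac1{2K}\sum_{e\in\Ed}\Phi(M_e)\le\frac12\sum_{e\in\Ed}\Phi(a_e).$$
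For $e\notin\Ed'$ we have $a_e^2/(1+M_e)\ge\Phi(a_e)/(2K)$. Hence $\Psi^*(v)\ge c\sum_e\Phi(a_e)$, which is equivalent to \eqref{laplace}. \qed

\subsection{The lower bound}
From now on $\E$ refers to $\mu$. We shall deform the surface along a vector field that leaves its steep edges unchanged. This idea goes back to Richthammer \cite{Ri} and to Mi\l o\'s and Peled \cite{MiP}. It requires steep edges to be rare, which for Lipschitz surfaces was shown by Cohen-Alloro and Peled \cite{CP}. For convex potentials the following bound suffices.

\begin{lemma}\label{lem-dens}
If the linear forms $\eta_e$, $e\in F$, are linearly independent, then their joint density at $(s_e)_{e\in F}$ is at most $\prod_{e\in F}7De^{-U(s_e)}$.
\end{lemma}

\begin{proof}
By Pr\'ekopa's theorem, the density is $\prod_ee^{-U(s_e)}$ times an even log-concave function. So it is enough to bound it at the origin.

When $\partial$ is identified to a point, $F$ becomes a forest. Choose a root in each tree, taking $\partial$ if it belongs to the tree. For each of the $k=|F|$ non-root vertices $x$, let $Y_x$ be $\phi(x)$ minus the value at its root. The vector $Y$ is a unimodular linear image of $(\eta_e)_{e\in F}$. Let $\varrho$ be its density. Translating $\phi(x)$ translates $Y_x$ and no other coordinate of $Y$, so Lemma \ref{lem-mom} gives
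$$\int|\partial_x\varrho|\le\E|\partial_xH|\le5D .$$

A density on the line is bounded by half of its total variation. By the chain rule and Jensen's inequality, the differential entropy of $Y$ therefore satisfies
$$h(Y)\ge\sum_xh\big(Y_x\,|\,(Y_{x'})_{x'\ne x}\big)\ge-\sum_x\log\Big(\frac12\int|\partial_x\varrho|\Big)\ge-k\log\frac{5D}2 .$$
Integrating $\log\varrho(0)\le\log\varrho(y)-\la y,\nabla\log\varrho(y)\ra$ against $\varrho$ gives $\log\varrho(0)\le k-h(Y)$. Thus $\varrho(0)\le(5eD/2)^k\le(7D)^k$.
\end{proof}

Fix $f\in\R^\Omega$ and let $v=\G f$. Then $\la f,w\ra=\la\nabla v,\nabla w\ra$ for all $w$, and $\la\G f,f\ra=\|\nabla v\|^2$.

\textbf{Step 1:} \emph{steep edges.} Let $\epsilon\in(0,\frac14)$ be a constant depending only on $D$, to be fixed shortly. Define $\rho$ by $\int_\rho^\infty e^{-U}=\epsilon$. Then $\rho>\epsilon$, since $\int_0^1e^{-U}>\frac12$, and $U'(\rho)\le1/\epsilon$ by convexity. Call an edge \emph{steep} if $|\eta_e|>\rho-\epsilon$.

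By a \emph{path} we mean a self-avoiding path $\gamma$ with $|\gamma|\ge1$ edges, all of whose vertices, except possibly the last, lie in $\Omega$. Let $\mathbf 1_\gamma$ be the indicator that all its edges are steep. The forms $\eta_e$, $e\in\gamma$, are linearly independent. Moreover, any $e\in\Ed$ forms a linearly independent family together with some $|\gamma|-1$ other edges of $\gamma$. Since $\int_{|s|>\rho-\epsilon}e^{-U}\le4\epsilon$, Lemma \ref{lem-dens} gives, with $\beta=28D\epsilon$,
\begin{equation}\label{peierls}
\E\mathbf 1_\gamma\le\beta^{|\gamma|},\qquad\E\chi_e\le\frac{14D}\epsilon,\qquad\E[\chi_e\mathbf 1_\gamma]\le\frac{14D}\epsilon\beta^{|\gamma|-1},
\end{equation}
where $\chi_e=U''(\eta_e)\mathbf 1_{\{|\eta_e|\le\rho\}}$.

For $x\in\Omega$ put
$$Z_x=\sum_{\gamma\text{ starting at }x}\mathbf 1_\gamma\,|\gamma|\sum_{e\in\gamma}(\nabla_ev)^2,$$
and put $Z_x=0$ on $\partial$. An edge lies on at most $2kD^{k-1}$ paths of length $k$. Fix $\epsilon$ so small that $\sum_{k\ge1}2k^2D^{k-1}\beta^k\le1/(8D)$. Then \eqref{peierls} yields
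\begin{equation}\label{Z}
\sum_x\E Z_x\le\frac{\|\nabla v\|^2}{8D},\qquad\sum_x\sum_{e\ni x}\E[\chi_eZ_x]\le C\|\nabla v\|^2 .
\end{equation}

\textbf{Step 2:} \emph{the vector field.} Let $\Pi_s=\Pi_s(\phi)$ be the orthogonal projection of $\R^\Omega$ onto
$$\{w:\nabla_ew=0\text{ whenever }|\eta_e|>s\}.$$
On each cluster formed by the edges with $|\eta_e|>s$, the function $\Pi_sv$ equals $0$ if the cluster meets $\partial$, and equals the average of $v$ otherwise. Define the bounded Lipschitz vector field
$$W(\phi)=\frac1\epsilon\int_{\rho-\epsilon}^\rho\Pi_sv\dd s .$$
By this description of $\Pi_s$ and the Cauchy--Schwarz inequality along paths, $|\Pi_sv(x)-v(x)|^2\le Z_x$ for $s\ge\rho-\epsilon$. Consequently,
\begin{equation}\label{W}
|W_x-v(x)|^2\le Z_x,\qquad\nabla_eW=0\ \text{ if }\ |\eta_e|>\rho .
\end{equation}

The ranges of the $\Pi_s$ increase with $s$, so the jumps of $s\mapsto\Pi_sv$ are mutually orthogonal. For almost every $\phi$, each jump is located at $s=|\eta_e|$ for a form $\eta_e$ that is unique up to sign. This location depends on at most two coordinates of $\phi$, with derivatives $\pm1$, while the jump itself is locally constant. Hence the Jacobian matrix $W'$ satisfies, almost everywhere,
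\begin{equation}\label{DW}
\|W'\|_{\mathrm{HS}}^2\le\frac2{\epsilon^2}|\Pi_\rho v-\Pi_{\rho-\epsilon}v|^2\le\frac2{\epsilon^2}|v-\Pi_{\rho-\epsilon}v|^2\le\frac2{\epsilon^2}\sum_xZ_x .
\end{equation}

\textbf{Step 3:} \emph{the lower bound in \eqref{main}.} Let $\delta W=\sum_x(\partial_xW_x-W_x\partial_xH)$. The first and second derivatives of $H$ are bounded, so by mollification and truncation the identity \eqref{bochner}, with $H$ in place of $V$, applies to $X=Y=W$. For $e=(x,y)$ we have $(\nabla_eW)^2\le3((\nabla_ev)^2+Z_x+Z_y)$. By \eqref{peierls}--\eqref{DW},
$$\E(\delta W)^2\le\E\|W'\|_{\mathrm{HS}}^2+\sum_e\E[\chi_e(\nabla_eW)^2]\le C\|\nabla v\|^2 .$$
On the other hand, $\|\nabla w\|^2\le2D|w|^2$ for all $w$. So \eqref{Z} and \eqref{W} give
$$-\E[\la f,\phi\ra\,\delta W]=\E\la f,W\ra=\|\nabla v\|^2+\E\la\nabla v,\nabla(W-v)\ra\ge\tfrac12\|\nabla v\|^2 .$$
The Cauchy--Schwarz inequality now yields $\Var_\mu\la f,\phi\ra\ge c\|\nabla v\|^2$. \qed

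\section{Random Lipschitz functions: proof of Theorem \ref{thm-Lip}}\label{sec-Lip}

Here $r=1$. It is classical that $\G(x,x)\asymp1$ for $d\ge3$, and that $\max_x\G(x,x)\asymp\G(0,0)\asymp\log n$ for $d=2$. The variance estimates follow from Theorem \ref{thm-main}.

\textbf{Step 1:} \emph{tails and upper bounds for the maximum.} For $t\ge1$, apply \eqref{tail} to
$$A=\{v:v(x)\ge t,\ |\nabla_ev|\le1\text{ for all }e\}.$$
On $A$ we have $\cI(v)\ge c\|\nabla v\|^2$. If $d=2$, then $\|\nabla v\|^2\ge t^2/\G(x,x)\ge ct^2/\log n$.

If $d\ge3$, extend $v\in A$ by zero to $\Z^d$. The extension is $1$-Lipschitz, so $v\ge t/2$ on at least $ct^d$ vertices. The discrete Sobolev inequality gives
$$\|\nabla v\|^2\ge c\|v\|_{2d/(d-2)}^2\ge ct^d .$$
By symmetry, $\mu(|\phi(x)|\ge t)$ is therefore at most $2e^{-ct^2/\log n}$ for $d=2$, and at most $2e^{-ct^d}$ for $d\ge3$. A union bound gives the upper estimates for the maximum.

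\textbf{Step 2:} \emph{the lower bound for the maximum when $d\ge3$.} We may assume that $n$ is large. Let $R=\lfloor c_0(\log n)^{1/d}\rfloor$ and $k=(2R+1)^d$, with $c_0$ so small that $2^{k+1}\le n$. Choose $n^2$ disjoint, pairwise non-adjacent cubes of radius $R$ in $\Omega$, and condition on $\phi$ outside them. The restrictions of $\phi$ to the cubes become independent and uniform on $k$-dimensional polytopes.

If $|\phi|>R/2$ somewhere outside the cubes, the maximum is already large. Otherwise, for each cube, the function
$$\bar\phi(y)=\min_z\{\phi(z)+|y-z|_1\},$$
with $z$ ranging over the outer boundary of the cube, belongs to the polytope and is at least $R/2$ at the center $o$. The map $\phi\mapsto(\phi+\bar\phi)/2$ has Jacobian $2^{-k}$ and sends $\{|\phi(o)|<R/8\}$ into its complement in the polytope. So $|\phi(o)|\ge R/8$ with conditional probability at least $2^{-k-1}\ge1/n$. Hence $\max|\phi|\ge R/8$ with probability at least $1-e^{-n}$. \qed

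\section{Final comments}\label{sec-final}

\subsection{Nonlinear observables}
The recently proved Kannan--Lov\'asz--Simonovits inequality \cite{BKL} states that $\Var F\le C\,\E\la\Sigma F',F'\ra$ for every log-concave measure with covariance $\Sigma$, where $F'$ is the gradient of $F$ and $C$ is universal. It was not used above. Combined with Theorem \ref{thm-main}, it gives
$$\Var_\mu F\le C(D)\,r^2\int\la\G F',F'\ra\dd\mu$$
for all Lipschitz $F$. Thus the conclusion of the Brascamp--Lieb inequality for uniformly convex potentials holds, up to a constant, for every admissible potential.

\subsection{What remains open}
Convexity is used throughout, and we do not settle the conjecture of \cite{BLL} for non-convex potentials. Our estimates determine the order of the covariance but do not identify a scaling limit. We have not optimized the dependence on $D$. The complete graph shows that $C(D)$ grows at least linearly.

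\appendix
\section{Moment maps with bounded Hessian}

The following statement is essentially known \cite{CK,Kl,Fa}. We derive the form we need from two results on the Brenier map from $e^{-\varphi}$ to $e^{-V}$, for $\varphi$ and $V$ finite and convex on $\R^N$.
\begin{itemize}
\item[(a)] If $\nabla\varphi$ is $\alpha$-Lipschitz and $V''\succeq\kappa I$, then the map is $\sqrt{\alpha/\kappa}$-Lipschitz. This is Caffarelli's contraction theorem \cite{Ca,ChP}; the case $\varphi\in C^{1,1}$ follows by mollification.
\item[(b)] If $\varphi,V\in C^{k,1/2}_{\rm loc}$ with $k\ge0$, then the map is a $C^{k+1,1/2}_{\rm loc}$ diffeomorphism of $\R^N$. This is Caffarelli's regularity theory on unbounded domains \cite{CF}.
\end{itemize}

\begin{proposition}\label{prop-moment}
Let $\sigma=e^{-V}\mathrm dx$ be a centered probability measure on $\R^N$, with $V$ smooth and $V''\succeq\kappa I$, $\kappa>0$. There is a smooth function $\varphi$ with $0\prec\varphi''\preceq\kappa^{-1}I$ such that $\nabla\varphi$ is a diffeomorphism of $\R^N$ pushing $e^{-\varphi}\mathrm dz$ forward to $\sigma$.
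\end{proposition}

\begin{proof}
Let $\mathcal K$ be the set of convex functions $\varphi$ with $\kappa^{-1}$-Lipschitz gradient and $\varphi^*\in L^1(\sigma)$. It contains $|z|^2/(2\kappa)$, and its elements are coercive because $\varphi^*$ is finite. As in \cite{CK}, consider
$$\mathcal J(\varphi)=\log\int e^{-\varphi}-\int\varphi^*\dd\sigma .$$
This functional is invariant under translations and additive constants. We may thus normalize $\varphi(0)=\min\varphi=0$, so that $\varphi^*\ge\varphi^*(0)=0$.

Put $M=\int\varphi^*\dd\sigma$. By convexity, $\varphi^*\le A:=C(1+M)$ on the unit ball, with $C=C(\sigma)\ge1$. Hence $\varphi(z)\ge|z|/A-1$, and $\mathcal J(\varphi)\le C'+N\log(1+M)-M$. So $M$ is bounded along a maximizing sequence. The Arzel\`a--Ascoli theorem, dominated convergence and Fatou's lemma produce a maximizer $\varphi\in\mathcal K$. Add a constant so that $\nu=e^{-\varphi}\mathrm dz$ is a probability measure.

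Let $\nabla\psi$ be the Brenier map from $\nu$ to $\sigma$. It is $\kappa^{-1}$-Lipschitz by (a), and
$$\int\psi\dd\nu+\int\psi^*\dd\sigma=\int\la z,\nabla\psi\ra\dd\nu\le\int\varphi\dd\nu+\int\varphi^*\dd\sigma .$$
Therefore $\psi\in\mathcal K$ and
$$0\ge\mathcal J(\psi)-\mathcal J(\varphi)\ge\log\int e^{\varphi-\psi}\dd\nu-\int(\varphi-\psi)\dd\nu .$$
By the equality case of Jensen's inequality, $\varphi-\psi$ is constant. So $\nabla\varphi$ pushes $\nu$ forward to $\sigma$, and repeated use of (b) completes the proof.
\end{proof}

\end{document}
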